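\documentclass{article}
\usepackage{amsmath,amssymb}
\newcommand{\ave}[1]{\langle #1\rangle}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\Op}{O_{\prec}}

\title{Joint Eigenphase Distribution of Random--Matrix Ensembles for Semi--Separable Systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A chaotic system built from two integrable parts can be modelled by a product of two unitary matrices with independent random phases and a Haar--distributed relative eigenbasis. We determine the joint distribution of all $N$ eigenphases of this product. It is that of the circular orthogonal or unitary ensemble, displaced by a single random M\"obius map. The error in total variation is $(\ln N)^C/N$, which is optimal apart from the logarithms. The predicted correction to the number variance follows rigorously, as the second moment of a Laplace--distributed fluctuation. In the unitary case we also obtain the form factor at all times and find a dip of order one at the Heisenberg time.
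\end{abstract}

Kicked systems, and many other standard examples of quantum chaos, alternate between two integrable motions. Their propagator is a product of two factors with Poissonian spectra, yet its own spectrum resembles that of Dyson's circular orthogonal or unitary ensemble (COE or CUE). To learn how far the resemblance goes, one draws the relative eigenbasis of the factors at random. The resulting ensembles are called DODO and DUDU. In this letter we determine their joint eigenphase distribution for large dimension $N$, and so control all bounded spectral statistics on all scales at once.

Po\'zniak, \.Zyczkowski and Ku\'s \cite{pzk} conjectured on numerical grounds that these ensembles have COE and CUE statistics. Prosen, Seligman and Weidenm\"uller \cite{psw} found that the number variance exceeds Dyson's value by $(2/\pi^2)\sin^2(\pi L/N)$. They counted powers of $1/N$ in the form factor at fixed time, which does not control the sum over all times. Moments of fixed order are now covered by the Weingarten calculus \cite{cs} and by second--order freeness \cite{mss}. For sums of Haar--rotated Hermitian matrices, local universality \cite{cl} and a mesoscopic central limit theorem \cite{bsx} are known, but these do not describe the joint law of all levels. Closest in method is the work of Avni, Glazer, Keevash and Lifshitz \cite{agkl}. They bound characters of the classical groups by $|\chi(g)|\le\chi(1)^\epsilon$ when the first few powers of $g$ have traces below $N^{c\epsilon}$, with $c=10^{-6}$. Our problem has traces of size $\sqrt N$ and needs the critical exponent $1/2$. With time--reversal invariance it also needs the symmetric space ${\rm U}(N)/{\rm O}(N)$ in place of a group.

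Let $X$ and $Y$ be diagonal with independent uniform phases. Let $O$ be independent of them and Haar distributed on ${\rm O}(N)$ (DODO, $\beta=1$) or ${\rm U}(N)$ (DUDU, $\beta=2$). We put
\begin{equation}
T=XOYO^{-1},\qquad p_m=\tr T^m,\qquad K(m)=\ave{|p_m|^2}.
\end{equation}
We write $\nu$ for the law of the spectrum of $T$, and $\mu$ for that of the COE or CUE. For $|r|<1$, let $\mu_r$ be the image of $\mu$ when every eigenvalue is moved by $z\mapsto(z+r)/(1+\bar rz)$. This is the Poisson--kernel ensemble \cite{mps},
\begin{equation}
\frac{d\mu_r}{d\mu}=\prod_{j=1}^N\left(\frac{1-|r|^2}{|1-\bar rz_j|^2}\right)^{\kappa},\qquad \kappa=\frac\beta2(N-1)+1 .
\label{poisson}
\end{equation}
Throughout, $N$ is large, $\ell=\ln N$, and $C$ denotes absolute constants. A quantity is \emph{negligible} if it decays faster than every power of $N$. We write $a\prec b$, or $a=\Op(b)$, if $|a|\le\ell^Cb$. For random $a$, an event of negligible probability is excepted. The total variation norm is $\|\sigma\|=\sup_{|h|\le1}|\int h\,d\sigma|$.

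Let $W=Z_1Z_2$, where $Z_1,Z_2$ are independent standard complex Gaussians. On the negligible event $|W|>\ell^2$ we reset $W$ to zero. Our main result is
\begin{equation}
\frac{\ell^{-C}}{N}\le\big\|\nu-\ave{\mu_{W/N}}_W\big\|\le\frac{\ell^{C}}{N}.
\label{main}
\end{equation}
The M\"obius map changes every spacing by a factor $1+O(\ell^2/N)$. Hence the limiting spacing distribution and the limiting local point process are those of the circular ensemble.

At long range the map is visible. Let $E(n;L)$ be the probability of finding $n$ levels in an arc of $L$ mean spacings, and let $\Sigma^2(L)$ be the variance of $n$. With $s_L=\sin(\pi L/N)$ we shall deduce, uniformly in $0\le L\le N$,
\begin{gather}
\sum_n\Big|E_\nu(n;L)-\frac12\int_{-N}^{N}e^{-|\xi|}\,E_\mu\Big(n;L+\frac{\xi}{\pi}s_L\Big)d\xi\Big|\prec\frac1N ,
\label{count}\\
\Sigma^2_\nu(L)=\Sigma^2_\mu(L)+\frac{2}{\pi^2}s_L^2+\Op(1/N).
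\label{var}
\end{gather}
Eq.~(\ref{var}) proves the leading--order prediction of Ref.~\cite{psw}. The term of order $1/N$ proposed there lies within our error. For DUDU we prove in addition, uniformly in $m\ge1$,
\begin{equation}
K(m)=\min(m,N)+\delta_{m,1}-\frac1{\sqrt5}\left(\frac{3-\sqrt5}{2}\right)^{|m-N|}+\Op(1/N).
\label{dip}
\end{equation}
The third term cannot be seen in any expansion at fixed $m$.

The proof of Eq.~(\ref{main}) has two parts. We first show that $d\nu/d\mu$ depends, up to a negligible error, only on a polylogarithmic number of traces. We then find the joint law of these traces.

We need some standard facts about $\mu$ \cite{forrester,haake}. For the CUE, $K(m)/m=\min(1,N/m)$. For the COE,
\[
\frac{K(m)}m=2\min(1,N/m)-\sum_{j=1}^{\min(m,N)}\frac1{j+\max(m,N)-(N+1)/2}.
\]
Both sequences tend to zero and have bounded variation, uniformly in $N$. The relation $\Sigma^2(L)=2\pi^{-2}\sum_m m^{-2}\sin^2(\pi mL/N)K(m)$ and summation by parts then give
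\begin{equation}
\Sigma_\mu^2(L)\le C\ell,\qquad |d\Sigma^2_\mu/dL|\le C/(Ns_L).
\label{circ}
\end{equation}
In the CUE, $n$ is a sum of independent Bernoulli variables, so $\ave{e^{\pm(n-L)}}\le N^C$. Alternate levels of two superposed independent COE spectra form a CUE spectrum \cite{gunson}. In both ensembles, therefore,
\begin{equation}
\ave{e^{\pm(n-L)/2}}_\mu\le N^C .
\label{tail}
\end{equation}

For the first part we use Fourier analysis, in the manner of Diaconis and Shahshahani \cite{ds}. Let $\mathcal S$ be the manifold of symmetric unitary ($\beta=1$) or unitary ($\beta=2$) matrices, with metric $\tr dS\,dS^\dagger$. It is a compact symmetric space, so its curvature is nonnegative. For integers $\lambda_1\ge\dots\ge\lambda_N$, its spherical functions are
\begin{equation}
\phi_\lambda(S)=\Big\langle\prod_{j=1}^N\Delta_j(OSO^{-1})^{\lambda_j-\lambda_{j+1}}\Big\rangle_O ,
\label{sph}
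\end{equation}
where $\Delta_j$ is the leading principal minor of order $j$ and $\lambda_{N+1}=0$. They are normalized zonal or Schur polynomials times powers of the determinant, and they have the following properties \cite{mac}.

(i) As a function of the eigenvalues, $\phi_\lambda$ is a convex combination of monomials whose exponent vectors lie in the convex hull of the permutations of $\lambda$. On $\mathcal S$ its modulus is unchanged by a common shift of the $\lambda_i$, and by $\lambda\to(-\lambda_N,\dots,-\lambda_1)$.

(ii) $\ave{\phi_\lambda(T)}_O=\phi_\lambda(X)\phi_\lambda(Y)$.

(iii) The functions $\psi_\lambda=e^{\Lambda}\phi_\lambda$ form an orthonormal basis of $L^2(\mu)$. They are eigenfunctions of the Laplacian with eigenvalues $-c_\lambda$. Here
\[
\Lambda=\frac\beta2\sum_{i<j}\ln\Big(1+\frac{2(\lambda_i-\lambda_j)}{\beta(j-i)}\Big),\qquad
c_\lambda=\sum_i\lambda_i^2+\frac\beta2\sum_{i<j}(\lambda_i-\lambda_j).
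\]

To estimate $|\psi_\lambda|$ we shift $\lambda$ so that a median entry vanishes. We put $k=\sum|\lambda_i|$ and $q=1+(\lambda_1-\lambda_N)/N$. Then
\begin{equation}
k\le4q\Lambda,\qquad c_\lambda\le Nqk,\qquad \Lambda\ge\frac{N-1}2\ln q,\qquad \sum_\lambda e^{-\Lambda/10}\le e^{o(N)},
\label{elem}
\end{equation}
where the sum is taken modulo shifts. To check these bounds, note that $2\Lambda\ge\sum_{i<j}\ln[1+(\lambda_i-\lambda_j)/(j-i)]$ and $Nk/2\le\sum_{i<j}(\lambda_i-\lambda_j)\le Nk$. The first two follow, with $j-i\le N$ and $\ln(1+u)\ge u/(1+u)$. For the third, keep only the pairs with $i=1$ or $j=N$. For the last, concavity gives $2\Lambda\ge\ell\sum_{i<N}\ln(1+\lambda_i-\lambda_{i+1})$, as in Ref.~\cite{glm}, so the sum is at most $\zeta(\ell/20)^N$.

We call a spectrum \emph{$M$--regular} if the number of levels in every arc differs by at most $M$ from its length in mean spacings. We call $X$ \emph{good} if it is $\sqrt N\ell$--regular and
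\begin{equation}
|\psi_\lambda(X)|\le
\begin{cases}e^{\Lambda/2-\Lambda/\ell},&\ell^{13}\le\Lambda\le N,\\ e^{\Lambda/3},&\Lambda>N.\end{cases}
\label{key}
\end{equation}
We claim that $X$ is good outside an event of negligible probability. Regularity follows from the Dvoretzky--Kiefer--Wolfowitz inequality. For Eq.~(\ref{key}) we distinguish three cases.

The first case is $q\le2N^{1/10}$. It includes all $\Lambda\le N$, for which Eq.~(\ref{elem}) gives $q\le e^3$. Here we assume only that $X$ is $M$--regular with $M=2\sqrt N\ell$. Its ordered phases are then $\gamma_j+M\delta_j$, with $\gamma_j=2\pi(j-\frac12)/N$ and $|\delta_j|\le2\pi/N$. We interpolate between the picket fence and $X$ by $S(t)={\rm diag}\{e^{i(\gamma_j+t\delta_j)}\}$, and put $u(t)=\ln|\psi_\lambda(S(t))|$.

For real $t$ we use Wang's Harnack inequality \cite{wang}. For nonnegative Ricci curvature and $h\ge0$, the heat semigroup $P_s$ obeys
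\[
[P_sh(S)]^2\le P_s(h^2)(S')\,\exp[{\rm dist}(S,S')^2/2s].
\]
We take $h=|\psi_\lambda|$, so that $P_sh\ge e^{-sc_\lambda}h$. We let $S'$ be diagonal, with ordered phases $\omega_j\in(0,2\pi]$ drawn from $\mu$, so that $\ave{P_s(h^2)(S')}=1$. Taking logarithms, averaging with Jensen's inequality and optimizing $s$, we get
\[
u(t)\le\Big[c_\lambda\sum_j\ave{(\gamma_j+t\delta_j-\omega_j)^2}\Big]^{1/2}.
\]
The Cram\'er--von Mises identity gives $\sum_j\ave{(\omega_j-\gamma_j)^2}\le4\pi^2\max_L\Sigma^2_\mu(L)/N$. For complex $t$ we use property (i) instead. With Eqs.~(\ref{circ}) and (\ref{elem}), the two estimates read
\[
u(t)\le Cq\sqrt\Lambda\,(|t|+\sqrt\ell)\quad(t\in\mathbb R),\qquad
u(t)\le\Lambda+8\pi q\Lambda|t|/N\quad(t\in\mathbb C).
\]

Let $t_0=\sqrt\Lambda/(q\ell^2)$ and $t_1=N/(q\ell^2)$. For $\Lambda\ge\ell^{13}$ we have $t_0\ge\sqrt\ell$. Thus $u\le C\Lambda/\ell^2$ on $[-t_0,t_0]$, and $u\le\Lambda+C\Lambda/\ell^2$ for $|t|\le t_1$. If $M\le t_0$, the first bound suffices. Otherwise we put $t=t_0(\zeta+1/\zeta)/2$ and apply Hadamard's three--circles theorem to the annulus $1\le|\zeta|\le t_1/t_0$. This yields
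\begin{equation}
\frac{\ln|\psi_\lambda(X)|}{\Lambda}\le\frac{\ln(2M/t_0)}{\ln(t_1/t_0)}+\frac C{\ell^2}.
\end{equation}
For $\ell^{13}\le\Lambda\le N$, the ratio $t_0t_1/(2M)^2=\sqrt\Lambda/(16q^2\ell^6)$ diverges, while $\ln(t_1/t_0)\le\ell$. The first term on the right is then below $1/2-2/\ell$. For $\Lambda>N$ we have $2M/t_0\le N^{1/10+o(1)}$ and $t_1/2M\ge N^{2/5-o(1)}$, so that term is at most $1/5+o(1)$. This proves Eq.~(\ref{key}) in the first case. Since $|\phi_\lambda|\le1$, it also shows that, for every $\Lambda$,
\begin{equation}
|\phi_\lambda(X)|\le e^{N-3\Lambda/4}.
\label{narrow}
\end{equation}

The second case is $q>2N^{1/10}$ and $\Lambda\le N\ell^3$. Here $\Lambda/N$ diverges, so it suffices to extend Eq.~(\ref{narrow}) to $\sqrt N\ell$--regular $X$. We call an entry \emph{far} if $|\lambda_i|\ge N$. Each far entry differs by at least $N$ from at least $N/2$ others. Hence there are only $O(\ell^3)$ far entries, and we remove them in blocks.

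Suppose that $n=N-O(\ell^3)$ entries are left and that their spread $b=\lambda_1-\lambda_n$ exceeds $N^{11/10}$. By (i) we may assume $\lambda_n\le-b/2$. There is then a gap $a=\lambda_{n-s}-\lambda_{n-s+1}\ge b/\ell^4$ such that the last $s$ entries are far. Deleting them gives a sequence $\lambda'$ with
\begin{equation}
\Lambda-\Lambda'\le\frac{\beta s}2\sum_{j=1}^N\ln\frac{3b}j\le(1+o(1))\frac{\beta sN}2\ln\frac aN .
\label{drop}
\end{equation}
For an $M$--regular $X$ of dimension $n$, with $M\le2\sqrt N\ell$, we show that
\begin{equation}
|\phi_\lambda(X)|\le e^{-3(\Lambda-\Lambda')/4}\sup_{X'}|\phi_{\lambda'}(X')| ,
\label{step}
\end{equation}
where $X'$ has dimension $n-s$ and is $(M+Cs)$--regular.

We split $S=OXO^{-1}$ into blocks $S_{ij}$, with $S_{22}$ of size $s$. In Eq.~(\ref{sph}) we first average over rotations of the leading $n-s$ coordinates. The minors of order $n-s$ and higher are invariant and have modulus at most one, and $|\Delta_n|=1$. The others produce the polynomial $\phi_{\lambda''}(S_{11})$, where $\lambda''_i=\lambda_i-\lambda_{n-s}$. Now $S_{11}=U(0)$ for the characteristic function (cf.\ Ref.~\cite{neretin})
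\[
U(\zeta)=S_{11}+\zeta S_{12}(1-\zeta S_{22})^{-1}S_{21}.
\]
Almost surely $U$ is analytic for $|\zeta|\le1$. Indeed, a unimodular eigenvalue of $S_{22}$ would place an eigenvector of $X$ in a random subspace of dimension $s<n-M$.

For $|\zeta|=1$ the matrix $U(\zeta)$ is unitary, and it is symmetric if $\beta=1$. The difference $U(\zeta)\oplus1_s-S$ has rank at most $2s$. Interlacing, applied to the Hermitian parts of all rotations $e^{i\alpha}S$, shows that $U(\zeta)$ is $(M+Cs)$--regular. The maximum principle therefore gives Eq.~(\ref{step}) with the prefactor
\[
\ave{|\det S_{11}|^a}\le\ave{e^{-a\|S_{12}\|^2/2}},\qquad \|S_{12}\|=\|X\Omega-\Omega S_{22}\| .
\]
Here the matrix norm is that of Hilbert and Schmidt, and $\Omega$ consists of the last $s$ columns of $O^{-1}$.

To bound the prefactor, let $\Gamma=\Omega R$ be the polar decomposition of a real or complex Gaussian matrix with entries of variance $1/n$. The factor $R$ is independent of $\Omega$, and $\frac12\le R\le2$ with probability at least $\frac12$. We choose an $a^{-1/2}$--net, with at most $(Csa)^{s^2}$ points, for the complex $s\times s$ matrices of operator norm at most $4$. On the event just named, the point $\Xi$ nearest to $R^{-1}S_{22}R$ obeys $\|X\Gamma-\Gamma\Xi\|^2\le8\|S_{12}\|^2+8/a$. The prefactor is thus at most
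\[
4\sum_\Xi\ave{e^{-a\|X\Gamma-\Gamma\Xi\|^2/16}}\le
4\sum_\Xi\prod_{i=1}^n\min\Big\{1,\Big[\Big(\frac a{16n}\Big)^s|\det(X_{ii}-\Xi)|^2\Big]^{-\beta/2}\Big\}.
\]
We have integrated over the independent rows of $\Gamma$. For $\beta=1$ we used $\det\re H\ge\det H$, valid for positive semidefinite $H$.

By regularity, all but $o(N)$ of the $X_{ii}$ are farther than $\ell^{-4}$ from the $s=O(\ell^3)$ eigenvalues of $\Xi$. The prefactor is therefore at most $(a/N)^{-(1-o(1))\beta sN/2}$. With Eq.~(\ref{drop}) this proves Eq.~(\ref{step}). We iterate until the spread is at most $N^{11/10}$. Meanwhile $M$ grows only by $O(\ell^3)$, so Eq.~(\ref{narrow}) applies in the final dimension. This settles the second case.

The third case is $\Lambda>N\ell^3$. Let $\mathcal V$ be the Vandermonde determinant of $X$. Dyson's integral \cite{forrester} states that $\ave{|\mathcal V|^\alpha}=\Gamma(1+\alpha N/2)/\Gamma(1+\alpha/2)^N$ for $\alpha>-2/N$. Taking $\alpha=-1/N$, we see that $|\mathcal V|\ge e^{-N\ell^2}$ outside a negligible event. Where this holds, the law of the spectrum of $X$ is at most $e^{3N\ell^2}\mu$. By orthonormality, Eq.~(\ref{elem}) and Markov's inequality,
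\[
\sum_\lambda|\psi_\lambda(X)|^2e^{-\Lambda/10}\le e^{4N\ell^2}
\]
outside a negligible event. This completes the proof of Eq.~(\ref{key}).

We now fix good $X$ and $Y$. Let $\nu_{XY}$ be the law of the spectrum of $e^{i\varphi}T$, with $\varphi$ uniform. By (ii), the mean of $\psi_\lambda$ under this law is $e^{-\Lambda}\psi_\lambda(X)\psi_\lambda(Y)$ if $\sum\lambda_i=0$, and zero otherwise. The squared moduli of the coefficients with $\Lambda\ge\ell^{13}$ add up to at most
\begin{equation}
\sum_{\ell^{13}\le\Lambda\le N}e^{-4\Lambda/\ell}+\sum_{\Lambda>N}e^{-2\Lambda/3}.
\label{l2}
\end{equation}
A sequence with $\Lambda\le t\le N$ is, modulo shifts, a pair of partitions of total size $k\le Ct$. There are at most $e^{C\sqrt t}$ such pairs. This count and Eq.~(\ref{elem}) show that both sums are negligible. In particular $\nu_{XY}$ has a density with respect to $\mu$, of $L^2$ norm at most $e^{2\ell^{13}}$.

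The remaining $\lambda$ have $k<N$ and zero sum, so their median vanishes without a shift. They are \emph{short}, by which we mean that $\sum\lambda_i=0$ and $\sum|\lambda_i|\le d=\lfloor\ell^{14}\rfloor$. By (i), their $\psi_\lambda$ are polynomials in $p_{\pm1},\dots,p_{\pm d}$. With a later use in mind we put $D=d^3$ and $F=(p_1,\dots,p_D)$. Up to a negligible error in $L^1(\mu)$, the density of $\nu_{XY}$ is a function of $F$. The same holds for $\nu$ by averaging. It holds for $\mu_r$ with $r\prec1/N$ by expanding the logarithm of Eq.~(\ref{poisson}). Consequently, \emph{the distance between any two mixtures of these laws equals the distance between the corresponding laws of $F$, up to a negligible error.}

In the second part we find the law of $F$ by Stein's method. That method has been applied to traces in Refs.~\cite{stein}, and total variation bounds for the CUE are in Ref.~\cite{jl}. To reach total variation we invert the matrix of derivatives, as in Malliavin calculus. The divergence of a vector field is defined by $\ave{Vh}=-\ave{h\dv V}$. Suppose that $p_m\prec1$, and that there are constants $W_m\prec1$ and smooth complex vector fields $U_m$ with
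\begin{equation}
\begin{gathered}
U_mp_n=\frac{2mN}\beta\delta_{n,-m}+\Op(1),\qquad \dv U_m=-N(p_m-W_m)+\Op(1),\\
U_lU_mp_n\prec N,\qquad \bar U_lU_mp_n\prec N
\end{gathered}
\label{crit}
\end{equation}
for $1\le l,m,|n|\le D$. Suppose also that all these quantities are bounded by a power of $N$. We show that the law of $F$ is then within $\Op(1/N)$ of that of independent complex Gaussians with means $W_m$ and variances $2m/\beta$.

Let $x_a$ be the real and imaginary parts of $\sqrt{\beta/m}\,(p_m-W_m)$, and $V_a$ those of $\sqrt{\beta/m}\,U_m/N$. Then $\Theta_{ab}=V_ax_b-\delta_{ab}$, $V_c\Theta_{ab}$ and $R_a=\dv V_a+x_a$ are all $\prec1/N$. Take a smooth $h$ of compact support, with $|h|\le1$ and Gaussian mean $\bar h$. The Ornstein--Uhlenbeck semigroup $Q_t$ obeys $|\nabla Q_th|\le(e^{2t}-1)^{-1/2}$. Hence $v=-\int_0^\infty\nabla Q_th\,dt$ satisfies $|v|\le\pi/2$ and solves $\sum_a(\partial_av_a-x_av_a)=h-\bar h$.

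Let $\chi$ be a smooth cutoff which equals one for $\|\Theta\|\le\frac14$ and zero for $\|\Theta\|\ge\frac12$. With $J=\chi\,(1+\Theta)^{-1}$ we have $\chi\,\partial_av_a=\sum_bJ_{ab}V_bv_a$. Integration by parts gives
\[
\ave{\chi\,(h-\bar h)}=-\sum_{a,b}\big\langle v_a\,[V_bJ_{ab}+J_{ab}R_b-(J_{ab}-\chi\delta_{ab})x_b]\big\rangle\prec1/N .
\]
Since $\ave{1-\chi}$ is negligible, the assertion follows.

We verify Eq.~(\ref{crit}) for $T$ at fixed good $X,Y$. Put $\hat Y=OYO^{-1}$, $\tilde T=\hat YX$ and $\epsilon=2-\beta$. For a word $w=X^{a_1}\hat Y^{b_1}\cdots X^{a_g}\hat Y^{b_g}$ with nonzero exponents, we define a complex vector field on the group by $V_wO=(w-\epsilon w^T)O$. Then
\begin{align}
V_wp_n&=n\tr[(w-\epsilon w^T)(\tilde T^n-T^n)],\label{act}\\
\dv V_w&=\sum_{w=PQ}\pm\,(\tr P\,\tr Q-\epsilon\tr PQ^T).\label{div}
\end{align}
The sum runs over the $2g$ cuts which follow a power of $X$ (sign $+$) or of $\hat Y$ (sign $-$). To see this, note that a generator $A$ changes $w$ by $\sum\pm PAQ$. The divergence is the trace of the linear map from $A$ to the change in $w-\epsilon w^T$.

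We call a nontrivial word \emph{mixed} if it is not conjugate, in the free group, to a power of $X$ or $\hat Y$. For words of length at most $4D$ we claim that
\begin{equation}
\tr w\prec\sqrt N\quad\text{if $w$ is nontrivial},\qquad \tr w\prec1\quad\text{if $w$ is mixed}.
\label{words}
\end{equation}
On ${\rm SO}(N)$ and ${\rm U}(N)$, a function with Lipschitz constant $A$ is subgaussian about its mean with variance parameter $CA^2/N$ \cite{meckes}. We may replace ${\rm O}(N)$ by ${\rm SO}(N)$ because $Y$ commutes with a reflection. For $\tr w$ the Lipschitz constant is at most $8D\sqrt N$, so only the means need attention.

We show by induction on the length that the means are at most $M_*=8\pi D\sqrt N\ell$. For powers of $X$ or $\hat Y$ this follows from regularity by partial integration. A mixed word is first cyclically reduced to the form above. The last cut in Eq.~(\ref{div}) contributes $-N\tr w$, and all other cuts have shorter nontrivial factors. Since $\ave{\dv V_w}=0$,
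\[
|\ave{\tr w}|\le4D(M_*^2+CD^2+N)/N\prec1 .
\]
This closes the induction and proves Eq.~(\ref{words}).

For $m=1$, Eq.~(\ref{div}) gives $\dv V_T=-Np_1+\tr X\tr Y$, and we take $U_1=V_T$. For $m\ge2$ it gives
\[
\dv V_{T^m}=-Np_m+\tr X\,\tr(T^{m-1}\hat Y)+\tr Y\,\tr(XT^{m-1})+\Op(1).
\]
The two products are of order $\sqrt N$. We cancel them by choosing
\[
U_m=V_{T^m}+\frac{\tr X}N\,V_{T^{m-1}\hat Y}+\frac{\tr Y}N\,V_{XT^{m-1}} .
\]
By Eqs.~(\ref{div}) and (\ref{words}), the condition on the divergence now holds with $W_m=0$ for $m\ge3$ and
\begin{equation}
W_1=\frac{\tr X\,\tr Y}N,\qquad W_2=\frac{(\tr X)^2\tr Y^2+(\tr Y)^2\tr X^2}{N^2}.
\label{means}
\end{equation}
In Eq.~(\ref{act}) with $w=T^m$, the words $T^m\tilde T^n$ and $\tilde T^mT^n$ are mixed. So is $T^{m+n}$ unless $n=-m$. The two added fields produce words with unequal exponent sums in $X$ and $\hat Y$. These are nontrivial, and their coefficients are $\prec N^{-1/2}$. This gives the first condition in Eq.~(\ref{crit}). The last two hold because the trace of any word has modulus at most $N$.

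For $\mu_r$ with $r\prec1/N$ we use the eigenphases $\theta_j$ and the fields $U_m=(2i/\beta)\sum_je^{im\theta_j}\partial/\partial\theta_j$. Then $U_mp_n=-(2n/\beta)p_{m+n}$ and
\[
\dv U_m=-Np_m-\sum_{a=1}^{m-1}p_ap_{m-a}+\Big(1-\frac2\beta\Big)mp_m+\frac{2\kappa}\beta\sum_{n\ge1}(r^np_{m-n}-\bar r^np_{m+n}).
\]
Concentration gives $p_n\prec1$ under $\mu$ for $1\le|n|\le2D$. The same holds under $\mu_r$, since each level is moved by $O(|r|)$. Thus Eq.~(\ref{crit}) holds with $W_1=Nr$ and all other means zero.

We note a consequence for fixed phases. For good $X,Y$ we have $W_2\prec N^{-1/2}$. Hence $\nu_{XY}$ is within $\Op(N^{-1/2})$ of the $\varphi$--average of $\mu_r$ with $r=e^{i\varphi}\tr X\tr Y/N^2$.

It remains to average over $X$ and $Y$. Let $\mathcal G(W_1,W_2)$ be the Gaussian mean of a test function bounded by one. Its derivatives of any fixed order are bounded by constants. With $\xi=\tr X/\sqrt N$ and $\eta=\tr Y/\sqrt N$, Eq.~(\ref{means}) reads $W_1=\xi\eta$ and $W_2=(\xi^2\tr Y^2+\eta^2\tr X^2)/N$. We expand $\mathcal G$ to first order in $W_2$, with a mean error $C\ave{|W_2|^2}=O(1/N)$.

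For any smooth $g$, Taylor expansion in the single phase $Y_{jj}$ gives $|\ave{Y_{jj}^2\,g(\eta)}|\le C\sup|\nabla^2g|/N$, and likewise for $X$. The linear term therefore has mean $O(1/N)$. A uniform phase and a standard complex Gaussian share all moments up to order three. Replacing the phases one at a time, as in Lindeberg's method, we find
\[
\ave{\mathcal G(W_1,W_2)}=\ave{\mathcal G(Z_1Z_2,0)}+O(1/N).
\]
The laws of $F$ under $\nu$ and under $\ave{\mu_{W/N}}$ thus differ by $\Op(1/N)$. By the first part, this proves the upper bound in Eq.~(\ref{main}).

For the lower bound we use the exact values $K(1)=3N/(N+2)$ for DODO and $K(1)=2N/(N+1)$ for DUDU \cite{psw}. The M\"obius map sends $p_1$ to $Nr+(1-|r|^2)\sum_{m\ge1}(-\bar r)^{m-1}p_m$. The mixture therefore has $K(1)=1+K_\mu(1)+O(N^{-2})$, which exceeds the exact value by $4/(\beta N)+O(N^{-2})$. Since $p_1\prec1$ under both laws, their distance is at least $\ell^{-C}/N$.

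We turn to the counting statistics. The preimage under the M\"obius map of an arc of length $L$, centred at phase zero, has length
\[
L'=L+\frac2\pi\sum_{m\ge1}\frac{\re W^m}{mN^{m-1}}\sin\frac{m\pi L}N=L+\frac{2\re W}\pi\,s_L+O\Big(\frac{s_L|W|^2}N\Big).
\]
The characteristic function of $2\re Z_1Z_2$ is $\ave{e^{-t^2|Z_1|^2}}=1/(1+t^2)$, so its density is $\frac12e^{-|\xi|}$. Moreover $\sum_n|E_\mu(n;L_1)-E_\mu(n;L_2)|\le2|L_1-L_2|$. Eq.~(\ref{count}) now follows from Eq.~(\ref{main}).

By Eq.~(\ref{tail}), $n-L\prec1$ under the mixture. The same is true under $\nu$, by the Cauchy--Schwarz inequality and the $L^2$ bound on the density of $\nu_{XY}$. Eq.~(\ref{main}) therefore applies to the variance, and gives
\[
\Sigma^2_\nu(L)=\ave{\Sigma^2_\mu(L')}+\ave{(L'-L)^2}+\Op(1/N).
\]
With Eq.~(\ref{circ}) this is Eq.~(\ref{var}).

In the unitary case we can also evaluate the form factor. For $m\le d$, Eq.~(\ref{dip}) follows from the law of $F$. Near $m=N$ a further argument is needed, because $|p_m|^2$ is of order $N$. We condition on $X$ and $Y$ being good, which changes $K(m)$ negligibly.

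Now $\psi_\lambda$ is a ratio of Slater determinants, with exponents $\lambda_i+N-i$ in the numerator. Multiplying the determinant with exponents $0,\dots,N-1$ by $|p_m|^2-N$ moves one exponent $a$ to $a+m$ and another, $b$, to $b-m$. The exchanges $a+m=b$ reduce the constant term to $\min(m,N)$. Every other nonzero term is $\pm\psi_\lambda$, with
\[
\lambda=[u,v;u',v']=(u+1,1^v,0,\dots,0,(-1)^{v'},-u'-1).
\]
If $a>b$, then $\sum|\lambda_i|=2m$. If $a<b$, then $v'=a$, $v=N-1-b$, $u=v'+j$ and $u'=v+j$, where $j=m-N$. The sign is then $-(-1)^{v+v'}$. By Eq.~(\ref{l2}) only short $\lambda$ matter. For $m>d$ we thus have $K(m)=\min(m,N)+G_j(1)$ up to a negligible error, where
\begin{equation}
G_j(\rho)=-\sum_{v,v'\ \text{(short $\lambda$)}}(-1)^{v+v'}\rho^{2(v+v'+j)}\ave{\psi_{[v'+j,v;v+j,v']}} .
\end{equation}
This is a polynomial of degree at most $d$, and it vanishes for $|j|>d$.

We compute it from a bounded observable. For $0\le\rho\le1-d^{-2}$ and $z=\rho e^{i\vartheta}$, let
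\[
\Phi=\frac{\det(1-\rho T)\det(1-\bar zT^\dagger)}{\det(1-zT)\det(1-\rho T^\dagger)}=\exp\Big[2i\,{\rm Im}\sum_{m\ge1}\frac{z^m-\rho^m}m\,p_m\Big].
\]
We put $\tau=|1-e^{i\vartheta}|^2$ and $c=(1-\rho^2)^2/|1-\rho z|^2$, so that $1/c\prec1$. The terms with $m>D=d^3$ are negligible. The law of $F$ therefore gives
\begin{equation}
\ave\Phi/c=(1+\rho^2\tau)^{-1}+\Op(1/N).
\label{phi1}
\end{equation}

We also expand $\Phi$ in Koike's universal characters $\chi_{\alpha\gamma}$ \cite{koike}. In terms of Schur functions they obey
\[
\sum_{\alpha,\gamma}s_\alpha(x)s_\gamma(y)\chi_{\alpha\gamma}(T)=\frac{\prod_{i,l}(1-x_iy_l)}{\prod_i\det(1-x_iT)\prod_l\det(1-y_lT^\dagger)} .
\]
If the partitions $\alpha,\gamma$ have at most $N$ parts together, $\chi_{\alpha\gamma}$ is the $\psi_\lambda$ with positive part $\alpha$ and negative part $\gamma$. Otherwise it is zero or plus or minus an irreducible character.

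We specialize the power sums of $x$ to $z^m-\rho^m$ and those of $y$ to $\rho^m-\bar z^m$. The right side becomes $\Phi/c$. On the left only empty partitions and hooks survive, with $s_{(u+1,1^v)}(x)=(z-\rho)z^u(-\rho)^v$ and $s_{(u'+1,1^{v'})}(y)=(\rho-\bar z)\rho^{u'}(-\bar z)^{v'}$. Terms with more than $N$ parts have total $L^2$ norm $O(e^{-\sqrt N})$, so their mean is negligible. Among the others, again only short $\lambda$ matter. Up to a negligible error,
\begin{equation}
\ave\Phi/c=1+\rho^2\tau\sum_jG_j(\rho)e^{ij\vartheta}.
\label{phi2}
\end{equation}

Multiplied by $1+\rho^2\tau$, the difference of the main terms in Eqs.~(\ref{phi1}) and (\ref{phi2}) is a polynomial in $\rho$ of degree at most $d+4$. It is $\prec1/N$ on $[0,1-d^{-2}]$. By the extremal property of the Chebyshev polynomials, its value at $\rho=1$ is at most a constant times its maximum on that interval. Hence
\[
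(2-2\cos\vartheta)\Big[\sum_jG_j(1)e^{ij\vartheta}+\frac1{3-2\cos\vartheta}\Big]\prec\frac1N .
\]
The fraction has Fourier coefficients $g_j=5^{-1/2}[(3-\sqrt5)/2]^{|j|}$. The sequence $G_j(1)+g_j$ thus has second differences $\prec1/N$, and it is negligible for $|j|>d$. Summing twice proves Eq.~(\ref{dip}).

The dip has total weight $\sum_jg_j=1$, so it balances the excess at $m=1$. That short--time features should reappear at the Heisenberg time was argued, on field--theoretic and semiclassical grounds, in Refs.~\cite{aa}. Eq.~(\ref{dip}) is a rigorous instance. We have not obtained its analogue for DODO.

To summarize, the spectrum of DODO or DUDU differs from that of the circular ensemble by one collective coordinate, up to an error $\Op(1/N)$ in total variation. That coordinate is $\tr X\tr Y/N$, and it acts on the levels as a M\"obius map. It leaves the limiting local statistics intact and adds a Laplace--distributed fluctuation to level counts at long range. In the unitary case it also rounds the corner of the form factor at the Heisenberg time.

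\end{document}
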